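\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{A sharp positive mass theorem without completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the mass of an asymptotically flat end in a possibly incomplete manifold of dimension $n \geq 3$ with nonnegative weighted scalar curvature. The bound involves the least area enclosing the other ends and the Minkowski content of the metric boundary in codimension $3-\frac{2}{n}$. In the unweighted case, it is attained by every Schwarzschild manifold, whatever the sign of the mass. It extends the positive mass theorem of Brendle and Wang to the optimal range of their coefficient. We also prove Bray's inequality for zero area singularities, and show that $3-\frac{2}{n}$ is the exact codimension threshold in the positive mass theorem for $L^\infty$ metrics.
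\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our results are stated in terms of the following notions. Throughout, $n \geq 3$, $\omega$ is the area of the unit sphere $S^{n-1}$, and
\[p = \frac{2(n-1)}{n}, \qquad q = \frac{2(n-1)}{n-2}, \qquad b = \frac{n-2}{n}.\]
Thus $\frac{1}{p}+\frac{1}{q}=1$, $b=p-1$, $qb=p$, and $p+1 = 3-\frac{2}{n}$.

\begin{definition}
Let $(M,g)$ be a connected Riemannian $n$-manifold, not necessarily complete. An asymptotically flat end is a closed domain $E_0 \subset M$ diffeomorphic to $\{x \in \mathbb{R}^n: r = |x| \geq 1\}$ on which the scalar curvature $R$ is integrable and
\[|g-\bar{g}| + r \, |\partial g| + r^2 \, |\partial^2 g| = O(r^{-\tau})\]
for some $\tau > \frac{n-2}{2}$. Here $\bar{g}$ is the Euclidean metric. The ADM mass $m(g)$ is normalized so that $(1+\frac{m}{2} r^{2-n})^{\frac{4}{n-2}} \bar{g}$ has mass $m$. An exterior domain is a closed connected domain $D \subset M$ with smooth compact boundary which is the union of a compact set and a set $\{r \geq r_0\} \subset E_0$. The mean curvature $H$ of $\partial D$ is taken with respect to the normal $\nu$ pointing into $D$, so large coordinate spheres have $H>0$.
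\end{definition}

\begin{definition}
A weight is a smooth function $\rho>0$ such that $E_0$, with the same coordinates, is also asymptotically flat for $\tilde{g} = \rho^{\frac{2}{n-1}} g$. We put $m(g,\rho) = m(\tilde{g})$ and, for $c \in \mathbb{R}$,
\[S_c(g,\rho) = R - 2 \, \Delta \log \rho - c \, |d\log \rho|^2.\]
\end{definition}

\begin{definition}
Let $d(x)$ be the distance from $x$ to the metric boundary of $M$, that is, the supremum of the radii of compact balls centered at $x$. If $g$ is complete, then $d \equiv \infty$. We define
\[a(g,\rho) = \Big ( \frac{1}{\omega} \inf_D \int_{\partial D} \rho \Big )^{\frac{1}{q}}, \qquad \cM(g,\rho) = \liminf_{t \to 0} \frac{p+1}{\omega \, t^{p+1}} \int_{\{d<t\}} \rho^b,\]
where $D$ ranges over exterior domains. Finally, for $a,w \geq 0$ we put
\[\cP(a,w) = \inf_{s \geq a} \Big ( \frac{s^2}{2} - ws \Big ) = \frac{1}{2} \, (a-w)_+^2 - \frac{1}{2} \, w^2.\]
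This function is nondecreasing in $a$ and nonincreasing in $w$.
\end{definition}

The following inequality is our main theorem.

\begin{theorem}
\label{main}
Let $(M,g)$ be a manifold without boundary, not necessarily complete, with an asymptotically flat end. Let $c > \frac{n-1}{n}$, and let $\rho$ be a weight with $S_c(g,\rho) \geq 0$ and $\cM(g,\rho)<\infty$. Then
\[m(g,\rho) \geq \cP \big ( a(g,\rho), \, C \, \cM(g,\rho)^{\frac{1}{p}} \big ),\]
where $C$ depends only on $n$ and $c$. If $\rho=1$, the inequality holds with $C = \frac{2}{n}$.
\end{theorem}

If $g$ is complete, or more generally if $\cM=0$, this is the Penrose inequality $m \geq \frac{1}{2} a^2$ with arbitrary ends and without a horizon. If $R \geq 0$, we always have
\[m(g) \geq -\frac{2}{n^2} \, \cM(g,1)^{\frac{n}{n-1}},\]
with no assumption on the behavior of $g$ near the metric boundary. For $\rho=1$, every Schwarzschild manifold gives equality in Theorem \ref{main}. The theorem fails for $c = \frac{n-1}{n}$, even if $g$ is complete. Both facts are verified in Section \ref{examples}. There is also a version for a single hypersurface.

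\begin{theorem}
\label{distance}
Let $(M,g)$ be as in Theorem \ref{main}, with $R \geq 0$. For every exterior domain $D$,
\[m(g) \geq \cP \bigg ( a(g,1), \, \frac{2}{n} \Big ( \frac{1}{\omega} \int_{\partial D} d^{-p} \Big )^{\frac{1}{p}} \bigg ).\]
\end{theorem}

We turn to the setting of Brendle and Wang \cite{BW}. Suppose that $g$ is complete, and that $g - (1+\alpha r^{2-n}) \bar{g}$ and $\rho - (1+\beta r^{2-n})$ are $O(r^{2-n-\delta})$ for some $\delta>0$, with corresponding bounds for all derivatives. A test function is a smooth function which vanishes outside some exterior domain and is constant near infinity in $E_0$. Put
\[\cQ_c(f) = \int_M \rho \, \Big ( |df|^2 + \frac{1}{2} \, S_c(g,\rho) \, f^2 \Big ),\]
and let $e$ be the infimum of $\cQ_c$ over test functions equal to $1$ near infinity. Theorem 1.5 in \cite{BW} asserts that $(n-1)\alpha+2\beta>0$ if
\begin{equation}
\label{dataset}
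\cQ_c(f) \geq \int_M \rho \, Q \, f^2 \quad \text{for all test functions } f,
\end{equation}
where $c = \frac{n+1}{n+2}$, $Q$ is positive and decays suitably, and $M$ has only one end if $n=3$. We improve this as follows.

\begin{corollary}
\label{datasets}
In this setting, let $n \geq 3$, allow arbitrary other ends, and suppose that $c > \frac{n}{n+1}$ and $e>-\infty$. Then there is a positive function $v$ such that $\rho v$ is a weight, $S_{2-1/c}(g,\rho v) \geq 0$, and
\[(n-1)\alpha + 2\beta \geq \frac{2e}{(n-2)\omega} + \frac{n-1}{n-2} \, a(g,\rho v)^2.\]
If \eqref{dataset} holds for a continuous $Q \geq 0$, then $e \geq \int_M \rho \, Q \, v^2$. In that case $(n-1)\alpha+2\beta \geq 0$, with strict inequality unless $Q \equiv 0$.

For every $c \leq \frac{n}{n+1}$, there are complete examples which satisfy \eqref{dataset} with $Q>0$ and have $(n-1)\alpha+2\beta<0$.
\end{corollary}

These results rest on an inequality for manifolds with boundary, in which the mean curvature may have either sign.

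\begin{theorem}
\label{boundary}
Let $(N,g)$ be an exterior domain with nonempty boundary $\Sigma$ and $R \geq 0$. Let $\omega a^q$ be the infimum of the boundary areas of exterior domains contained in $N$. Then
\[m(g) \geq \cP \bigg ( a, \, \frac{1}{n-1} \Big ( \frac{1}{\omega} \int_\Sigma H_+^p \Big )^{\frac{1}{p}} \bigg ).\]
\end{theorem}

\begin{corollary}
\label{zas}
Let $(N,g)$ be as in Theorem \ref{boundary}, and let $h$ be the harmonic function which vanishes on $\Sigma$ and tends to $1$ at infinity. Then
\[m(g) \geq -\frac{2}{(n-2)^2} \Big ( \frac{1}{\omega} \int_\Sigma |dh|^p \Big )^{\frac{n}{n-1}}.\]
\end{corollary}

For $n=3$, the right hand side is the regular mass $m_{\mathrm{reg}}(\Sigma)$ of Bray and Jauregui \cite{BJ}. They define the mass $m_{\mathrm{ZAS}}$ of a collection of zero area singularities as the supremum of $\limsup m_{\mathrm{reg}}(\Sigma_i)$ over sequences of surfaces converging to the singularities. Corollary \ref{zas} therefore proves Bray's conjectured inequality $m \geq m_{\mathrm{ZAS}}$.

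Our last result concerns bounded singularities.

\begin{theorem}
\label{bounded}
(i) Let $(M_0,g_0)$ be complete, and let $\mathcal{S} \subset M_0$ be compact with $\mathcal{H}^{n-3+\frac{2}{n}}(\mathcal{S})=0$. Let $g$ be a smooth metric on $M_0 \setminus \mathcal{S}$ which is uniformly equivalent to $g_0$, has an asymptotically flat end, and satisfies $R \geq 0$. Then $m(g) \geq 0$.

(ii) For every $\eps>0$, there are a compact set $\mathcal{S} \subset \mathbb{R}^n$ of Hausdorff and Minkowski dimension less than $n-3+\frac{2}{n}+\eps$ and a smooth asymptotically flat metric $g$ on $\mathbb{R}^n \setminus \mathcal{S}$, uniformly equivalent to $\bar{g}$, with $R \geq 0$ and $m(g)<0$.
\end{theorem}

The positive mass theorem is due to Schoen and Yau \cite{SY} and to Witten \cite{Witten}. Lesourd, Unger, and Yau \cite{LUY} introduced shielding in order to allow arbitrary ends, and Cecchini and Zeidler \cite{CZ} obtained distance estimates in the spin case. Brendle and Wang \cite{BW}, building on \cite{BHHSZ}, treated all dimensions. X.~Wang \cite{XWang} observed that the spinor proof of their theorem works for $c>\frac{n}{n+1}$, and Liu \cite{Liu} found the corresponding sharp threshold in the spectral Geroch problem. Khuri, J.~Wang, and J.~Wang \cite{KWW} proved Theorem \ref{bounded}(i) for singular sets of dimension less than $n-3+\frac{2}{n}$; see also \cite{WWX}. They asked where the true threshold lies between codimensions $2$ and $3-\frac{2}{n}$, and part (ii) answers this question.

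The Riemannian Penrose inequality was proved by Huisken and Ilmanen \cite{HI} and Bray \cite{Bray} for $n=3$, by Bray and Lee \cite{BL} for $n \leq 7$, and by Bi and Zhu \cite{BZ} in general. It is our main external input. The proof in \cite{BZ} uses \cite{BW}, so we do not obtain an independent proof of the positive mass theorem. Zhu \cite{Zhu} proved a version without horizon for $n=3$. A spacetime Penrose inequality, which we do not use, appears in \cite{OpenAI}. The inequality $m \geq m_{\mathrm{ZAS}}$ was proved by Robbins \cite{Robbins} for a single singularity in dimension three. Bray and Jauregui \cite{BJ},\cite{Bray2} derived it from the Penrose inequality and an unproven conformal conjecture, on which see \cite{Jauregui},\cite{Kumar}.

Here is an outline of the argument. To prove Theorem \ref{boundary}, we enlarge the metric conformally until the least area enclosure of $\Sigma$ detaches from $\Sigma$. We then apply the Penrose inequality and estimate the added mass by H\"older's inequality. This last step is taken from \cite{BJ}. The new point is the choice of conformal factor, which makes the conformal conjecture unnecessary. Its Neumann data are determined by the density of a maximal flow from $\Sigma$ to infinity, and it is constructed by a monotone iteration. The duality between flows and cuts that we use is classical \cite{Strang}.

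To prove Theorems \ref{main} and \ref{distance}, we apply Theorem \ref{boundary} outside a smoothed $\mu$-bubble in the sense of Gromov \cite{Gromov4}. The minimizing property of the bubble gives a trace inequality, which controls $\int H_+^p$. In the weighted case, we combine it with an energy identity for the conformal Laplacian.

Some questions remain open. We do not determine the best constant $C$ for nonconstant weights, and we do not classify the cases of equality. We also do not know whether $\cP(a,w)$ can be replaced by $\frac{1}{2}(a^2-w^2)$, which is larger when $a$ and $w$ are both positive.

\section{Proof of Theorem \ref{boundary}}

Let $(N,g)$, $\Sigma$, and $a$ be as in Theorem \ref{boundary}. Fix a smooth compactly supported function $V$ with $0 \leq V \leq R$. Let $\varphi$ solve
\begin{equation}
\label{phi}
2q \, \Delta \varphi = V \varphi \ \text{ in } N, \qquad \partial_\nu \varphi = 0 \ \text{ on } \Sigma, \qquad \varphi \to 1 \ \text{ at infinity}.
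\end{equation}
Then $0 < \varphi \leq 1$. We prove the following statement, which is Theorem \ref{boundary} when $V=0$.

\begin{proposition}
\label{key}
We have $m(g) \geq \cP(a,w)$, where $w = \frac{1}{n-1} \big ( \frac{1}{\omega} \int_\Sigma (\varphi H_+)^p \big )^{\frac{1}{p}}$.
\end{proposition}

\subsection{Enclosures and the Penrose inequality}
Extend $(N,g)$ smoothly a little beyond $\Sigma$. A competitor is a set $U \subset N$ of locally finite perimeter such that $N \setminus U$ is bounded. Its reduced boundary $\partial^* U$ is taken in the extension, so it may contain part of $\Sigma$. We write $\bar{U}$ for the support of the measure $1_U \, d\vol$. For a bounded continuous function $u \geq 1$, put
\[\cA(u) = \inf_U \int_{\partial^* U} u^q = \inf \Big \{ \int_N u^q \, |df|: f \in \mathrm{Lip}_c(N), \ f|_\Sigma = 1 \Big \}.\]
The two infima agree by approximation and the coarea formula. For the same reason, $\cA(1) = \omega a^q$.

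Theorem 1.2 in \cite{BZ} concerns a one-ended asymptotically flat manifold with $R \geq 0$ and compact almost-minimizing Caccioppoli boundary. It assumes that the boundary is its own outermost minimizing enclosure, that its regular part is minimal, and that the metric has a $C^{2,\alpha}$ extension across it. The conclusion is that the mass is at least $\frac{1}{2}(A/\omega)^{\frac{n-2}{n-1}}$, where $A$ is the boundary area. These assumptions hold for the exterior of an outermost minimizing enclosure which avoids $\Sigma$, since such an enclosure is locally area-minimizing in a smooth metric. We use the theorem in this form.

\begin{theorem}[Bray \cite{Bray}, Bray-Lee \cite{BL}, Bi-Zhu \cite{BZ}]
\label{penrose}
Suppose that $\hat{g} = u^{\frac{4}{n-2}} g$ is smooth and asymptotically flat with $\hat{R} \geq 0$, and that every minimizer $U$ for $\cA(u)$ satisfies $\bar{U} \cap \Sigma = \emptyset$. Then $m(\hat{g}) \geq \frac{1}{2} (\cA(u)/\omega)^{\frac{2}{q}}$.
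\end{theorem}

Minimizers exist because large coordinate spheres are mean convex.

\subsection{Conformal factors with prescribed Neumann data}
Given a smooth function $\sigma \geq 0$ on $\Sigma$, let $v$ solve
\[2q \, \Delta v = V v \ \text{ in } N, \qquad -q \, \partial_\nu v = \sigma \ \text{ on } \Sigma, \qquad v \to 0 \ \text{ at infinity}.\]
The map $\sigma \mapsto v$ is linear and order-preserving. Standard estimates for the Neumann Green's function give constants $\theta>0$, $r_0$, and $C$ such that
\begin{equation}
\label{green}
\|v\|_{C^\theta(N)} \leq C \, \|\sigma\|_{L^n(\Sigma)}, \qquad v \leq C \, \|\sigma\|_{L^1(\Sigma)} \, r^{2-n} \ \text{ for } r \geq r_0.
\end{equation}
Put $u = 1+v \geq 1$ and $\hat{g} = u^{\frac{4}{n-2}} g$. Then $\hat{g}$ is asymptotically flat, and
\begin{equation}
\label{conformal}
u^{\frac{n+2}{n-2}} \hat{R} = R + (R-V) v \geq 0, \qquad u^{\frac{n}{n-2}} \hat{H} = Hu - \sigma.
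\end{equation}
By Green's formula for $v$ and $\varphi$, the flux of $v$ at infinity is $-\frac{1}{q} \int_\Sigma \varphi \sigma$. Hence
\begin{equation}
\label{mass.change}
m(\hat{g}) = m(g) + \frac{1}{(n-1)\omega} \int_\Sigma \varphi \, \sigma.
\end{equation}

\subsection{A conformal factor generated by its own maximal flow}
We call a nonnegative function $j \in L^\infty(\Sigma)$ admissible for $u$ if
\begin{equation}
\label{admissible}
\int_\Sigma j f \leq \int_N u^q \, |df| \quad \text{for all nonnegative } f \in \mathrm{Lip}_c(N).
\end{equation}
One may think of $j$ as the density on $\Sigma$ of a divergence-free vector field of length at most $u^q$. Clearly $\int_\Sigma j \leq \cA(u)$. Functions $f$ which fall off linearly in a thin collar of $\Sigma$ show that $j \leq u^q$. The same test shows that any positive measure satisfying \eqref{admissible} has a density bounded by $u^q$.

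\begin{lemma}
\label{augment}
If $j$ is admissible for $u$, then there is an admissible $j' \geq j$ with $\int_\Sigma j' = \cA(u)$.
\end{lemma}

\textbf{Proof.}
For nonnegative $f \in \mathrm{Lip}_c(N)$, let $\mathcal{R}(f) = \int_N u^q |df| - \int_\Sigma jf \geq 0$. For $h \in C(\Sigma)$, let $P(h)$ be the infimum of $\mathcal{R}(f)$ over those $f$ with $f|_\Sigma \geq h$. The functional $P$ is sublinear and nonnegative, and it vanishes when $h \leq 0$. Since
\[\mathcal{R}(f) = \mathcal{R}(\min\{f,1\}) + \mathcal{R}((f-1)_+) \geq \mathcal{R}(\min\{f,1\}),\]
we have $P(1) = \cA(u) - \int_\Sigma j$. The Hahn-Banach theorem gives a linear functional $\mu \leq P$ on $C(\Sigma)$ with $\mu(1) = P(1)$. It is nonpositive on nonpositive functions, so it is a positive measure. The measure $j+\mu$ satisfies \eqref{admissible} and has total mass $\cA(u)$. Its density is the required function $j'$. \hfill $\square$ \\

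Fix a smooth function $k > H_+$ on $\Sigma$. Let $K_\eps$ be the integral operator on $\Sigma$ with kernel $\eps^{1-n} \chi(\dist_\Sigma(x,y)^2/\eps^2)$. Here $\chi \geq 0$ is smooth, supported in $[0,1)$, and normalized by $\int_{\mathbb{R}^{n-1}} \chi(|x|^2) \, dx = 1$. For small $\eps$, this operator is symmetric and smoothing, and $K_\eps h \to h$ uniformly for continuous $h$. Given a bounded $j \geq 0$, put
\[\sigma(j) = k \, K_\eps(j^{\frac{1}{q}}),\]
and let $u(j)$ be the conformal factor with Neumann data $\sigma(j)$. Note that $u(j)$ is nondecreasing in $j$.

\begin{lemma}
\label{fixed.point}
For each small $\eps$, there is a function $j$ which is admissible for $u=u(j)$ and satisfies $\int_\Sigma j = \cA(u)$. Moreover, $\|u\|_{C^\theta(N)}$ is bounded independently of $\eps$.
\end{lemma}

\textbf{Proof.}
Consider first any $j$ which is admissible for $u=u(j)$, and put $J = \int_\Sigma j$ and $\sigma=\sigma(j)$. H\"older's inequality gives $\|\sigma\|_{L^1} \leq C J^{\frac{1}{q}}$. Using the sphere of radius $r \geq r_0$ as a competitor, we obtain from \eqref{green}
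\[J^{\frac{1}{q}} \leq \cA(u)^{\frac{1}{q}} \leq C \, r^{\frac{n-2}{2}} + C \, r^{\frac{2-n}{2}} \, J^{\frac{1}{q}}.\]
Taking $r$ large, we find that $J \leq C$ and $\|\sigma\|_{L^1} \leq C$. Since $j \leq u^q$, we also have $\sigma \leq C \sup u$. Therefore
\[\|u\|_{C^\theta} \leq 1 + C \, \|\sigma\|_{L^n} \leq 1 + C \, (\sup u)^{1-\frac{1}{n}}.\]
This bounds $\|u\|_{C^\theta}$ and $\sup j$ independently of $j$ and $\eps$.

Now put $j_0=0$. Given $j_i$ admissible for $u(j_i)$, use Lemma \ref{augment} to choose $j_{i+1} \geq j_i$, admissible for $u(j_i)$, with $\int_\Sigma j_{i+1} = \cA(u(j_i))$. Since $u(j_{i+1}) \geq u(j_i)$, the function $j_{i+1}$ is also admissible for $u(j_{i+1})$. By the bounds above, $j_i$ increases to a bounded function $j$. By \eqref{green}, $u(j_i) \to u(j)$ uniformly. Both \eqref{admissible} and the identity $\int_\Sigma j_{i+1} = \cA(u(j_i))$ pass to the limit. \hfill $\square$

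\subsection{The minimizing enclosure avoids the boundary}
Let $j$ and $u$ be given by Lemma \ref{fixed.point}. They depend on $\eps$.

\begin{lemma}
\label{saturation}
Suppose that $\eps \to 0$ along a sequence, that $U=U_\eps$ minimizes $\cA(u)$, and that $x_\eps \in \bar{U} \cap \Sigma$. Then, along a subsequence,
\[\int_{\Sigma \cap B_\eps(x_\eps)} (u^q - j) = o(\eps^{n-1}).\]
\end{lemma}

\textbf{Proof.}
The functions $u$ are uniformly bounded above and below. Comparing $U$ with $U \setminus B_s(x_\eps)$ and using the isoperimetric inequality, we obtain the usual bounds
\[|\partial^* U \cap B_s(x_\eps)| \leq C s^{n-1}, \qquad \vol(U \cap B_s(x_\eps)) \geq C^{-1} s^n\]
for small $s$, uniformly in $\eps$. Dilate by $\eps^{-1}$ in Fermi coordinates centered at $x_\eps$. By the uniform H\"older bound, $u/u(x_\eps) \to 1$ locally uniformly. A subsequence of the dilated sets therefore converges in $L^1_{\mathrm{loc}}$ to a set $U_\infty$ which locally minimizes perimeter among subsets of the half-space $\mathbb{R}^n_+$. Intersecting a compact perturbation of $U_\infty$ with $\mathbb{R}^n_+$ does not increase its perimeter. So $U_\infty$ locally minimizes perimeter in $\mathbb{R}^n$. A nonempty minimizing set contained in a half-space is a half-space \cite[Theorem 17.4]{Giusti}. The volume bound shows that $0 \in \bar{U}_\infty$, and hence $U_\infty = \mathbb{R}^n_+$.

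For any competitor $U'$, put
\[\mathcal{R}(U') = \int_{\partial^* U' \setminus \Sigma} u^q - \int_{\Sigma \setminus \partial^* U'} j.\]
Approximate $1_{N \setminus U'}$ strictly in $BV$ of the interior of $N$. The traces converge in $L^1(\Sigma)$, so \eqref{admissible} gives $\mathcal{R}(U') \geq 0$. For the minimizer $U$, we have
\[0 = \cA(u) - \int_\Sigma j = \mathcal{R}(U) + \int_{\partial^* U \cap \Sigma} (u^q-j).\]
Thus $\mathcal{R}(U)=0$, and $j=u^q$ almost everywhere on $\partial^* U \cap \Sigma$. Take $U' = U \cup (B \cap N)$, where $B = B_{s\eps}(x_\eps)$. For almost every $s \in (1,2)$, the inequality $\mathcal{R}(U') \geq \mathcal{R}(U)$ becomes
\[\int_{\Sigma \cap B} j \geq \int_{\partial^* U \cap B} u^q - \int_{(\partial B \cap N) \setminus U} u^q.\]
Since $U_\infty = \mathbb{R}^n_+$, we can choose $s$ and a subsequence so that the last integral is $o(\eps^{n-1})$. By lower semicontinuity of the perimeter, the first integral on the right is at least $\int_{\Sigma \cap B} u^q - o(\eps^{n-1})$. As $j \leq u^q$, the lemma follows. \hfill $\square$

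\begin{lemma}
\label{no.contact}
If $\eps$ is small enough, every minimizer $U$ for $\cA(u)$ satisfies $\bar{U} \cap \Sigma = \emptyset$.
\end{lemma}

\textbf{Proof.}
We have $0 \leq u-j^{\frac{1}{q}} \leq u^q-j$, because $u \geq 1$. In the situation of Lemma \ref{saturation}, it follows that $K_\eps(j^{\frac{1}{q}})(x_\eps) = u(x_\eps)+o(1)$. Hence $Hu-\sigma(j) = (H-k)u+o(1) < 0$ at $x_\eps$. In view of \eqref{conformal}, we conclude that for all small $\eps$ and every minimizer $U$, the inequality $\hat{H}<0$ holds on $\bar{U} \cap \Sigma$.

Fix such an $\eps$, and suppose that $\bar{U} \cap \Sigma \neq \emptyset$. Let $t$ be the $\hat{g}$-distance from $\Sigma$. For small $t_0$, we have $\hat{\Delta} t < 0$ on $\bar{U} \cap \{t \leq t_0\}$, and $Z = U \cap \{t<t_0\}$ has positive volume. For almost every such $t_0$, the divergence theorem on $Z$ gives
\[|U \cap \{t=t_0\}|_{\hat{g}} < |\partial^* U \cap \{t<t_0\}|_{\hat{g}}.\]
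So $U \setminus Z$ has smaller boundary area than $U$, which is impossible. \hfill $\square$ \\

\textbf{Proof of Proposition \ref{key}.}
Take $\eps$ small, and write $\int_\Sigma j = \cA(u) = \omega s^q$. Since $u \geq 1$, we have $s \geq a$. By \eqref{conformal} and Lemma \ref{no.contact}, Theorem \ref{penrose} applies and gives $m(\hat{g}) \geq \frac{1}{2} s^2$. On the other hand,
\[\int_\Sigma \varphi \, \sigma(j) = \int_\Sigma K_\eps(\varphi k) \, j^{\frac{1}{q}} \leq \|K_\eps(\varphi k)\|_{L^p} \, \omega^{\frac{1}{q}} \, s.\]
With $w_\eps = \frac{1}{n-1} \, \omega^{-\frac{1}{p}} \|K_\eps(\varphi k)\|_{L^p}$, formula \eqref{mass.change} yields
\[m(g) \geq \frac{s^2}{2} - w_\eps s \geq \cP(a,w_\eps).\]
Let $\eps \to 0$, and then let $k \to H_+$ uniformly. \hfill $\square$ \\

\textbf{Proof of Corollary \ref{zas}.}
For $0<\eps<1$, the metric $\hat{g} = (\eps+(1-\eps)h)^{\frac{4}{n-2}} g$ has $\hat{R} \geq 0$ and $m(\hat{g}) \leq m(g)$. Since $\frac{np}{n-2}=q$, the integral of $\hat{H}_+^p$ over $(\Sigma,\hat{g})$ equals $\int_\Sigma (\eps H + (1-\eps) q \, |dh|)_+^p$. Apply Theorem \ref{boundary} to $\hat{g}$, use $\cP(a,w) \geq -\frac{1}{2} w^2$, and let $\eps \to 0$. \hfill $\square$

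\section{Proof of Theorems \ref{main} and \ref{distance}}
\label{shields}

We may assume that $M \setminus E_0$ is not relatively compact, so that every exterior domain has nonempty boundary. Indeed, otherwise $a=\cM=0$, and this remains true after deleting a point, because $n>p+1$.

\subsection{A trace inequality outside a $\mu$-bubble}

\begin{lemma}
\label{trace}
Let $N$ be an exterior domain. Let $k \geq 0$ be a continuous compactly supported function on $N$ with $k>H$ on $\partial N$. For each $\eps \in (0,1)$, there is an exterior domain $D \subset N$ with the following properties:
\begin{itemize}
\item $H \leq k+\eps$ on $\partial D$, and $|\partial D|$ is bounded independently of $\eps$.
\item Every Lipschitz function $f \geq 0$ on $D$ which vanishes where $k$ does satisfies
\[\int_{\partial D} f \leq \int_D (|df| - kf) + \eps \, \sup f.\]
\end{itemize}
\end{lemma}

\textbf{Proof.}
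Truncate $N$ at a mean convex coordinate sphere beyond the support of $k$. Proposition \ref{smoothing} gives a smooth domain $\Omega$, containing a neighborhood of $\partial N$, whose free boundary satisfies $H \leq k+\eps$ and which minimizes $\mathcal{F}(\Omega) = |\partial \Omega| - \int_\Omega k$ up to an error $\eps$. In particular, $|\partial \Omega| \leq |\partial N| + \int_N k + 1$. Let $D$ be the closure of the unbounded component of $N \setminus \Omega$. Comparison with $\Omega \cup (D \cap \{f>t\})$ gives
\[|\partial D \cap \{f>t\}| + \int_{D \cap \{f>t\}} k \leq |D \cap \{f=t\}| + \eps\]
for almost every $t>0$. Now integrate over $t \in (0,\sup f)$. \hfill $\square$

\subsection{The mass bound associated with a shield}
The next definition adapts the shielding functions of \cite{LUY}.

\begin{definition}
A shield is a continuous function $\eta: M \to [0,\infty]$ such that $\eta=0$ near infinity in $E_0$, the function $\eta^p$ is locally Lipschitz on $\{\eta<\infty\}$, and $\{\eta<\infty\}$ lies in the interior of an exterior domain. Its defect is
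\[I(\eta) = \int_{\{\eta<\infty\}} \big ( |d\eta^p| - \eta^{p+1} \big )_+.\]
\end{definition}

The integrand vanishes wherever $\eta = p/\delta$ for a function $\delta$ with $|d\delta| \leq 1$.

\begin{proposition}
\label{unweighted}
If $R \geq 0$ and $\eta$ is a shield with finite defect, then
\[m(g) \geq \cP \Big ( a(g,1), \, \tfrac{1}{n-1} \, (I(\eta)/\omega)^{\frac{1}{p}} \Big ).\]
\end{proposition}

\textbf{Proof.}
Choose an exterior domain $N$ containing $\{\eta<\infty\}$ in its interior. Put $k = \min\{\eta,\Lambda\}$, where $\Lambda>0$ exceeds the mean curvature of $\partial N$. Lemma \ref{trace} with $f=k^p$ gives $\int_{\partial D} k^p \leq I(\eta) + C\eps$. Hence $\|H_+\|_{L^p(\partial D)} \leq I(\eta)^{\frac{1}{p}} + o(1)$ as $\eps \to 0$. Every exterior domain in $D$ is an exterior domain in $M$. So the claim follows by applying Theorem \ref{boundary} to $D$ and letting $\eps \to 0$. \hfill $\square$ \\

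For the weighted case, write $\tilde{g} = e^{-2\psi} g$ with $\psi = -\frac{1}{n-1} \log \rho$. The area element of $\tilde{g}$ is $\rho$ times that of $g$, and
\begin{equation}
\label{weighted.scalar}
\tilde{R} = e^{2\psi} S_c(g,\rho) + \kappa \, |d\psi|_{\tilde{g}}^2, \qquad \kappa = (n-1)^2 c - (n-1)(n-2).
\end{equation}
The condition $c>\frac{n-1}{n}$ is equivalent to $\kappa>\frac{p}{2}$. We may therefore define $\lambda>0$ by
\begin{equation}
\label{lambda}
\frac{3p}{4\lambda} + \frac{p}{2\kappa} = 1.
\end{equation}
If $\eta^{\frac{b}{2}}$ is locally Lipschitz on $\{\eta<\infty\}$, we define the weighted defect
\[I_\rho(\eta) = \int_{\{0<\eta<\infty\}} \rho^b \, \eta^b \, \Big ( \lambda^2 \, |d\log \eta|^2 - \frac{1}{2} \, \eta^2 \Big )_+.\]
Its integrand is at most $4\lambda^2 b^{-2} \rho^b \, |d\eta^{\frac{b}{2}}|^2$. It vanishes wherever $\eta = \sqrt{2} \lambda/\delta$ with $|d\delta| \leq 1$.

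\begin{proposition}
\label{weighted}
If $c>\frac{n-1}{n}$, $S_c(g,\rho) \geq 0$, and $\eta$ is a shield with finite weighted defect, then
\[m(g,\rho) \geq \cP \Big ( a(g,\rho), \, \tfrac{1}{n-1} \, (I_\rho(\eta)/\omega)^{\frac{1}{p}} \Big ).\]
\end{proposition}

\textbf{Proof.}
In this proof, all quantities refer to $\tilde{g}$. Choose $N$ as before, and put $\eta_\Lambda = \min\{\eta,\Lambda\}$ and $k = e^\psi \eta_\Lambda$. Take $\Lambda$ so large that $k>H$ on $\partial N$. Let $D$ be given by Lemma \ref{trace}. Choose a smooth compactly supported $V$ with $0 \leq V \leq \tilde{R}$ and $V=\tilde{R}$ on the support of $k$. Let $\varphi$ solve \eqref{phi} on $D$. On $\{k>0\}$, put
\[\zeta = d\log(k\varphi), \qquad \mu = k^b \varphi^p.\]
The integrals over $D$ below are restricted to this set.

Test \eqref{phi} with the Lipschitz function $(k\varphi)^b$. Since $qb=p$, we obtain
\[0 = \int_D \mu \, \Big ( p \, \langle \zeta - d\log k,\zeta \rangle + \frac{V}{2} \Big ) \geq \int_D \mu \, \Big ( p \, |\zeta|^2 - p \, |d\log k| \, |\zeta| + \frac{\kappa}{2} \, |d\psi|^2 \Big ).\]
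Lemma \ref{trace} with $f=(k\varphi)^p \leq k^p$ gives
\[\int_{\partial D} (k\varphi)^p \leq \int_D \mu \, (p \, k \, |\zeta| - k^2) + C\eps.\]
Subtract $\lambda$ times the nonpositive integral above, and maximize the integrand over $|\zeta|$. The result is
\[\int_{\partial D} (k\varphi)^p \leq \int_D \mu \, \Big ( \frac{p}{4\lambda} \, (k + \lambda \, |d\log k|)^2 - k^2 - \frac{\lambda\kappa}{2} \, |d\psi|^2 \Big ) + C\eps.\]
We have $|d\log k| \leq |d\psi| + |d\log \eta_\Lambda|$. So the Cauchy-Schwarz inequality gives
\[(k + \lambda \, |d\log k|)^2 \leq \Big ( 3 + \frac{2\lambda}{\kappa} \Big ) \Big ( \frac{k^2}{2} + \frac{\lambda\kappa}{2} \, |d\psi|^2 + \lambda^2 \, |d\log \eta_\Lambda|^2 \Big ).\]
By \eqref{lambda}, the first factor on the right equals $\frac{4\lambda}{p}$. Using $\varphi \leq 1$, we arrive at
\[\int_{\partial D} (k\varphi)^p \leq \int_D k^b \, \Big ( \lambda^2 \, |d\log \eta_\Lambda|^2 - \frac{k^2}{2} \Big )_+ + C\eps.\]
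Rewriting the last integral in terms of $g$ produces the factor $e^{(b+2-n)\psi} = \rho^b$. The integral is therefore at most $I_\rho(\eta)$. Apply Proposition \ref{key} to $(D,\tilde{g})$, and let $\eps \to 0$. \hfill $\square$

\subsection{Construction of shields}
We first show that the ends at infinite distance contribute nothing to the defect.

\begin{lemma}
\label{far}
Suppose that $\eta_0$ has all the properties of a shield except possibly the last one, and that $\eta_0=\infty$ on $\{d<\eps\}$ for some $\eps>0$. Then there are shields $\eta$ with $I(\eta)$ arbitrarily close to, or less than, $I(\eta_0)$. The same holds for $I_\rho$ if $\eta_0^{b/2}$ is locally Lipschitz where it is finite.
\end{lemma}

\textbf{Proof.}
Choose $r_1>1$ so that $\eta_0=0$ on $E_1 = \{r \geq r_1\}$. Let $W = \{d>\frac{\eps}{2}\}$. For $x \in W$, let $\ell(x) \in [0,\infty]$ be the infimum of the lengths of paths in $W$ from $E_1$ to $x$. The closed $\frac{\eps}{4}$-neighborhood of a compact subset of $\{d \geq \frac{\eps}{2}\}$ is compact. Iterating this fact, we see that $\{\ell \leq L\} \setminus E_1$ is relatively compact for every $L$.

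Let $s=p$ in the unweighted case and $s=\sqrt{2}\lambda$ in the weighted case. For $L>2$, define
\[\eta_L = \frac{s \, \min\{\ell,1\}^{2/b}}{L-\ell} \ \text{ on } \{\ell<L\},\]
and $\eta_L=\infty$ on the rest of $W$. Put $\eta = \max\{\eta_0,\eta_L\}$ on $W$, and $\eta=\infty$ outside $W$. Then $\eta$ is a shield. Its defect is at most the sum of the defects of $\eta_0$ and $\eta_L$. The latter comes only from the fixed relatively compact set $\{0<\ell<1\}$, and it tends to $0$ as $L \to \infty$. \hfill $\square$ \\

\textbf{Proof of Theorem \ref{main}.}
The function $d$ is either $1$-Lipschitz or identically $\infty$, and it has a positive lower bound on $E_0$. If $d \equiv \infty$, we take $\eta_0=0$ in Lemma \ref{far}. Otherwise, for small $t>0$, put
\[\eta_0 = \frac{\sqrt{2} \lambda \, \min\{1,2(1-d/t)_+\}^{2/b}}{d-t/4} \ \text{ on } \{d>t/4\},\]
and $\eta_0=\infty$ elsewhere. The weighted defect comes only from the set $\{\frac{t}{2}<d<t\}$. Hence
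\[I_\rho(\eta_0) \leq C(n,c) \, t^{-p-1} \int_{\{d<t\}} \rho^b.\]
Let $t \to 0$ along a sequence which realizes $\cM(g,\rho)$. Lemma \ref{far} and Proposition \ref{weighted} give the first assertion.

Now let $\rho=1$, and put $\Theta(t) = \vol \{d<t\}$. This function is monotone and finite for small $t$. If $\Theta'(t) \geq A t^p$ for almost all small $t$, then integration gives $A \leq \omega \cM$. So, given $\delta>0$, there are arbitrarily small $t$ at which $\Theta$ is differentiable and $\Theta'(t) \leq (\omega \cM+\delta) \, t^p$. Fix such a $t$. For small $\eps,\tau>0$, put $\eta_0=\infty$ on $\{d \leq \eps\}$, put $\eta_0 = p/(d-\eps)$ on $\{\eps<d \leq t\}$, and put
\[\eta_0^p = \Big ( \frac{p}{t-\eps} \Big )^p \Big ( 1 - \frac{d-t}{\tau} \Big )_+ \ \text{ on } \{d \geq t\}.\]
Then
\[I(\eta_0) \leq \Big ( \frac{p}{t-\eps} \Big )^p \, \frac{\Theta(t+\tau)-\Theta(t)}{\tau}.\]
As $\eps,\tau \to 0$, the right hand side tends to a number not exceeding $p^p (\omega \cM+\delta)$. Since $\frac{p}{n-1} = \frac{2}{n}$, Lemma \ref{far} and Proposition \ref{unweighted} give the second assertion. \hfill $\square$ \\

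\textbf{Proof of Theorem \ref{distance}.}
The complete case is contained in Theorem \ref{main}, so assume that $d<\infty$. For $0<\eps<\min_{\partial D} d$, put
\[\delta(x) = \max_{y \in \partial D} \, \big ( d(y) - \eps - \dist(x,y) \big ).\]
This function is $1$-Lipschitz and equals $d-\eps$ on $\partial D$. The set $\{\delta \geq 0\}$ is compact, since it is covered by finitely many compact balls of the form $\bar{B}(y,d(y)-\frac{\eps}{2})$. On $M \setminus D$, put $\eta = p/\delta$ where $\delta>0$, and $\eta=\infty$ elsewhere. On $D$, put
\[\eta^p = (p/\delta)^p \, (1-\dist(\cdot,\partial D)/\tau)\]
within distance $\tau$ of $\partial D$, and $\eta=0$ elsewhere. For small $\tau$, this is a shield, and
\[\limsup_{\tau \to 0} I(\eta) \leq p^p \int_{\partial D} (d-\eps)^{-p}.\]
Apply Proposition \ref{unweighted}, and let $\eps \to 0$. \hfill $\square$ \\

\textbf{Proof of Theorem \ref{bounded}(i).}
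Note that $n-3+\frac{2}{n} = n-p-1$. Cover $\mathcal{S}$ by finitely many open $g_0$-balls of radii $r_i$, with $\sum_i r_i^{n-p-1}$ as small as we please. Let $t_i$ be the $g_0$-distance from the $i$-th center. Then $|dt_i|_g \leq \Lambda$ for a fixed constant $\Lambda$. Put $\eta_i=\infty$ for $t_i \leq r_i$, and $\eta_i = p\Lambda/(t_i-r_i)$ for $r_i<t_i \leq 2r_i$. Let $\eta_i^p$ decrease linearly in $t_i$ to $0$ on $[2r_i,3r_i]$ and vanish beyond. Then $I(\eta_i) \leq C r_i^{n-p-1}$, so $\eta_0 = \max_i \eta_i$ has arbitrarily small defect. On the component of $M_0 \setminus \mathcal{S}$ containing $E_0$, the function $d$ is bounded below by a positive multiple of the $g_0$-distance to $\mathcal{S}$. Thus Lemma \ref{far} applies to $\eta_0$, and Proposition \ref{unweighted} gives $m(g) \geq 0$. \hfill $\square$

\section{Proof of Corollary \ref{datasets}}

This section proves the inequalities in Corollary \ref{datasets}. The counterexamples are given in Section \ref{examples}. As in \cite{BW}, we pass to a pointwise condition by solving a linear equation. Put
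\[L = -\Delta - \langle d\log \rho,d\,\cdot\, \rangle + \frac{1}{2} \, S_c(g,\rho).\]
For any positive function $v$, expanding both sides shows that
\begin{equation}
\label{absorb}
S_{2-1/c}(g,\rho v) = \frac{2 \, Lv}{v} + \frac{1}{c} \, \big | (1-c) \, d\log \rho + d\log v \big |^2.
\end{equation}
Moreover, $c>\frac{n}{n+1}$ implies $2-\frac{1}{c}>\frac{n-1}{n}$.

\begin{lemma}
\label{solution}
If $e>-\infty$, there is a positive solution of $Lv=0$ on $M$ with
\[v = 1 - \frac{e}{(n-2)\omega} \, r^{2-n} + O(r^{2-n-\delta'})\]
for some $\delta'>0$, and with corresponding bounds for the derivatives. If \eqref{dataset} holds with $Q \geq 0$, then $e \geq \int_M \rho \, Q \, v^2$.
\end{lemma}

\textbf{Proof.}
Since $e>-\infty$, the form $\cQ_c$ is nonnegative on compactly supported functions. By strict domain monotonicity, the first Dirichlet eigenvalue of $L$ is positive on every compact domain. Exhaust $M$ by exterior domains $D_i$, and let $r_i \to \infty$. Solve $Lv_i=0$ on $D_i \setminus \{r>r_i\}$, with $v_i=0$ on $\partial D_i$ and $v_i=1$ on $\{r=r_i\}$. The solution is positive in the interior, and we extend it by $0$ and $1$. It minimizes $\cQ_c$ for these boundary values, so $\cQ_c(v_i) \to e$. Write $\Phi_s(f) = \int_{\{r=s\}} \rho \, \partial_\nu f$, with $\nu$ pointing toward infinity. Integration by parts gives
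\[\Phi_{r_i}(v_i) = \cQ_c(v_i) + o(1) \to e.\]

We have $S_c = O(r^{-n-\delta'})$ for some $\delta'>0$. So, if $r_0$ is large and $A \geq 1$, the functions $1 \pm A(r_0/r)^{1/2}$ are a supersolution and a subsolution on $\{r \geq r_0\}$. Let $h_i$ solve $Lh_i=0$ on $\{r_0 \leq r \leq r_i\}$, with boundary values $0$ and $1$. Then $1-(r_0/r)^{1/2} \leq h_i \leq 2$. It follows that $\partial_\nu h_i$ has a uniform positive lower bound on $\{r=r_0\}$, and that $\Phi_{r_i}(h_i)$ is bounded. By Green's formula,
\[\int_{\{r=r_0\}} \rho \, v_i \, \partial_\nu h_i = \Phi_{r_i}(h_i) - \Phi_{r_i}(v_i) \leq C.\]
The Harnack inequality now bounds $v_i$ on compact sets, and the barriers give $|v_i-1| \leq C r^{-1/2}$ for $r \geq r_0$. A subsequence converges locally smoothly to a positive solution $v$ which tends to $1$ at infinity.

By \cite{Meyers}, $v = 1+\gamma r^{2-n}+O(r^{2-n-\delta'})$ for some $\gamma$, after decreasing $\delta'$. Since $S_c$ is integrable on $E_0$, dominated convergence gives
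\[e = \lim_{i \to \infty} \Phi_{r_i}(v_i) = \lim_{s \to \infty} \Phi_s(v) = -(n-2) \, \omega \, \gamma.\]
The last assertion follows from \eqref{dataset} for $v_i$ and Fatou's lemma. \hfill $\square$ \\

By \eqref{absorb}, the weight $\rho v$ satisfies $S_{2-1/c}(g,\rho v) \geq 0$. Its mass is
\[m(g,\rho v) = \frac{n-2}{2(n-1)} \, \Big ( (n-1)\alpha + 2\beta - \frac{2e}{(n-2)\omega} \Big ).\]
Since $g$ is complete, Theorem \ref{main} gives $m(g,\rho v) \geq \frac{1}{2} \, a(g,\rho v)^2$. This is the inequality in Corollary \ref{datasets}.

\section{Examples showing that the results are sharp}
\label{examples}

\subsection{Equality for Schwarzschild manifolds}
For $m \geq 0$, the Schwarzschild manifold is complete and $a^2=2m$. For $m<0$, write the metric as $(1-2mr^{2-n})^{-1} dr^2 + r^2 g_{S^{n-1}}$ with $r>0$. Then $a=0$, and $d \sim \frac{2}{n} \, |2m|^{-\frac{1}{2}} r^{\frac{n}{2}}$ as $r \to 0$. The sphere $\{d=t\}$ has area asymptotic to $\omega \, (\frac{n}{2} |2m|^{\frac{1}{2}} t)^p$. Hence $\frac{2}{n} \cM^{\frac{1}{p}} = |2m|^{\frac{1}{2}}$. So equality holds in Theorem \ref{main} for every $m$. For $m<0$, equality is approached in Theorems \ref{distance} and \ref{boundary} as the sphere shrinks to the singularity.

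\subsection{Failure at the endpoint of the range of coefficients}
On $(0,\infty) \times S^{n-1}$, consider
\[\tilde{g} = \frac{dr^2}{1+2r^{2-n}+2r^{2-2n}} + r^2 g_{S^{n-1}}.\]
This metric has mass $-1$ and scalar curvature $\tilde{R} = 2n(n-1) \, r^{-2n}$. Choose a smooth function $\chi$ with $0 \leq \chi \leq (1-r)_+$ and $\chi=1-r$ near $0$. Define $\psi$ by $\psi' = -n\chi/r$ and $\psi=0$ for $r \geq 1$. For $0<r<1$,
\[\frac{n-1}{n} \, |d\psi|_{\tilde{g}}^2 = \tilde{R} \, \chi^2 \, \Big ( 1+r^n+\frac{1}{2} \, r^{2n-2} \Big ) \leq \tilde{R} \, (1-r)^2 (1+2r) < \tilde{R}.\]
Near $r=0$, the function $e^\psi$ is comparable to $r^{-n}$, and the radial length element of $\tilde{g}$ is comparable to $r^{n-1} dr$. So $g=e^{2\psi} \tilde{g}$ is complete. Put $\hat{\rho} = e^{-(n-1)\psi}$. By \eqref{weighted.scalar}, $S_{(n-1)/n}(g,\hat{\rho})>0$, whereas $m(g,\hat{\rho})=-1$. Thus Theorem \ref{main} fails for $c=\frac{n-1}{n}$.

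Next, let $c=\frac{n}{n+1}$, $\rho=\hat{\rho}^{1/c}$, and $v=\rho^{c-1}$, so that $\rho v = \hat{\rho}$. By \eqref{absorb}, $Lv=Qv$, where $Q = \frac{1}{2} S_{(n-1)/n}(g,\hat{\rho})>0$. Since $v=1$ near infinity, every test function satisfies
\[\cQ_c(f) = \int_M \rho \, v^2 \, |d(f/v)|^2 + \int_M \rho \, Q \, f^2.\]
Hence \eqref{dataset} holds for this $c$, and a fortiori for all smaller $c$. In isotropic coordinates, $g$, $\rho$, and $Q$ have the asymptotics required in \cite{BW}, with $\alpha=-\frac{2}{n-2}$ and $\beta=0$. This proves the last assertion of Corollary \ref{datasets}.

\subsection{Proof of Theorem \ref{bounded}(ii)}
The idea is to replace the singular sphere of a negative mass Schwarzschild metric by many small copies of the same configuration, and to iterate.

Fix $\theta \in (0,1)$. Let $\lambda>0$ be small, and put $\mu=\lambda^{1-\theta}$. Let $x_1,\hdots,x_l$ be a maximal $\lambda$-separated subset of $S^{n-1}$, so that $l$ is comparable to $\lambda^{1-n}$. Let $\omega m_i$ be the area of the Voronoi cell of $x_i$. Define
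\[h(x) = 1 - (1-\mu) \sum_{i=1}^l m_i \, |x-x_i|^{2-n}, \qquad T_i(y) = x_i + \frac{\lambda}{8} \, y.\]
The balls $T_i(B_2)$ are disjoint. The function $U(x) = (1-|x|^{2-n})_+$ equals $1$ minus the average of $|x-y|^{2-n}$ over $y \in S^{n-1}$. Compare this average with the sum, at a point $x$ outside $\bigcup_i T_i(B_1)$. The cells within distance $O(\lambda)$ of $x$ contribute an error $O(\lambda)$. The other cells contribute $O(\lambda \log \frac{1}{\lambda})$, by the mean value theorem. Thus, as $\lambda \to 0$,
\[h = \mu + (1-\mu) \, U + o(\mu) \quad \text{uniformly outside } \textstyle\bigcup_i T_i(B_1).\]
In particular, $h$ is positive there, and $h=(1+o(1))\mu$ on $T_i(\bar{B}_2 \setminus B_1)$.

Regard $U$ as a function of the radius. Fix $s \in (1,2)$ with $U(s)<\frac{1}{8} U(2)$, and put $\gamma = 2\mu/U(2)$. On the annulus $T_i(\bar{B}_2 \setminus B_s)$, both $h$ and $\gamma \, h \circ T_i^{-1}$ are positive and harmonic. For small $\lambda$, the first is the smaller one on the outer boundary, and the second is the smaller one on the inner boundary. A regularized minimum of the two is a smooth positive superharmonic function. It equals $h$ near the outer boundary and $\gamma \, h \circ T_i^{-1}$ near the inner boundary.

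Let $K$ be the attractor of the similarities $T_i$. Define $u$ on $\mathbb{R}^n \setminus K$ as follows. Outside $\bigcup_i T_i(B_2)$, put $u=h$. On the annuli, let $u$ be the regularized minimum. On the remaining set, define $u$ recursively by $u \circ T_i = \gamma u$ on $B_s \setminus K$. Since $\bigcup_i T_i(\bar{B}_2) \subset B_s$, the function $u$ is well defined, smooth, positive, and superharmonic. The metric $g_1=u^{\frac{4}{n-2}} \bar{g}$ has $R \geq 0$ and mass $-2(1-\mu)<0$. On $B_s \setminus K$, it satisfies $T_i^* g_1 = \vartheta^2 g_1$, where
\[\vartheta = \frac{\lambda}{8} \, \gamma^{\frac{2}{n-2}} = C(n) \, \lambda^{\frac{n-2\theta}{n-2}}.\]

It remains to change coordinates. Put $T_i'(y) = x_i+\vartheta y$, and let $\mathcal{S}$ be the attractor of these maps. For small $\lambda$, we have $\vartheta<\frac{\lambda}{8}$. Choose a diffeomorphism
\[F: \mathbb{R}^n \setminus \textstyle\bigcup_i T_i'(B_s) \to \mathbb{R}^n \setminus \bigcup_i T_i(B_s)\]
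which is the identity outside $\bigcup_i T_i(B_2)$, is radial about $x_i$ in $T_i(B_2)$, and equals $T_i \circ (T_i')^{-1}$ near $T_i'(\partial B_s)$. The rule $F \circ T_i' = T_i \circ F$ on $B_s$ extends $F$ to a diffeomorphism from $\mathbb{R}^n \setminus \mathcal{S}$ to $\mathbb{R}^n \setminus K$.

Let $g=F^* g_1$. On $B_s \setminus \mathcal{S}$, pulling back by $T_i'$ multiplies both $g$ and $\bar{g}$ by $\vartheta^2$. The two metrics are uniformly equivalent outside $\bigcup_i T_i'(B_s)$, and therefore on all of $\mathbb{R}^n \setminus \mathcal{S}$. The set $\mathcal{S}$ is self-similar with disjoint pieces. So its Hausdorff and Minkowski dimensions both equal $\log l/\log \frac{1}{\vartheta}$. As $\lambda \to 0$, this tends to $\frac{(n-1)(n-2)}{n-2\theta}$. As $\theta \to 0$, that number tends to $n-3+\frac{2}{n}$. \hfill $\square$

\appendix

\section{One-sided smoothing of $\mu$-bubbles}

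In dimensions $n \geq 8$, a $\mu$-bubble may be singular. We need only an upper bound for its mean curvature, and such a bound survives smoothing. The idea of passing to an equidistant hypersurface and rounding its corners is due to Gromov \cite{GromovPS}. We give a proof because we also need to control the area.

\begin{proposition}
\label{smoothing}
Let $X$ be a compact connected Riemannian manifold whose boundary is the disjoint union of nonempty closed hypersurfaces $\partial_- X$ and $\partial_+ X$. Let $k$ be a continuous function. Assume that $H<k$ on $\partial_- X$ with respect to the inward normal, and that $H>k$ on $\partial_+ X$ with respect to the outward normal. For sets $\Omega$ which contain a neighborhood of $\partial_- X$ and avoid a neighborhood of $\partial_+ X$, put $\mathcal{F}(\Omega) = |\partial^* \Omega| - \int_\Omega k$, where the boundary is taken in the interior of $X$. For each $\eps>0$, there is such a set $\Omega$ with smooth boundary, with $H \leq k+\eps$ for the normal pointing out of $\Omega$, and with $\mathcal{F}(\Omega) \leq \inf \mathcal{F}+\eps$.
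\end{proposition}

\textbf{Proof.}
By uniform approximation, we may assume that $k$ is smooth. It suffices to obtain the conclusions with $C\eps$ in place of $\eps$. The boundary conditions provide barriers, so there is a minimizer $\Omega_0$ whose boundary $\Gamma$ lies in the interior of $X$. The regular part of $\Gamma$ satisfies $H=k$. If a ball in the complement of $\Omega_0$ touches $\Gamma$ at $y$, then every tangent cone at $y$ lies in a half-space, and so $y$ is a regular point (see \cite{Giusti},\cite{Maggi}).

Let $t=\dist(\cdot,\Omega_0)$. Let $\delta>0$ be small compared to $\eps$, and put $A = \{\frac{\delta}{2} \leq t \leq 3\delta\}$. Along a minimizing geodesic from $y \in \Gamma$, the Riccati equation shows that the parallel hypersurfaces satisfy $H \leq k(y)+Ct$. Consequently,
\begin{equation}
\label{tube}
\vol \{s_1<t \leq s_2\} \leq (1+C\delta) \, (s_2-s_1) \, |\Gamma| \quad \text{for } 0 \leq s_1<s_2 \leq 3\delta.
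\end{equation}

\textit{Step 1: Approximation by a finite minimum.} Given $x \in A$, let $y$ be a nearest point on $\Gamma$. Bend a small piece of $\Gamma$ around $y$ into $\Omega_0$, increasing its second fundamental form at $y$ by a small multiple of the metric. The distance from this piece is smooth near $x$, is at least $t$, and equals $t$ at $x$. Add $\dist(\cdot,x)^4$, and extend by a partition of unity. This yields a smooth function $f_x \geq t$ on $X$, with equality only at $x$. In an open neighborhood $B_x$ of $x$, it satisfies $0<|df_x|<1+\eps$, and its level sets have $H<k+\eps$.

Choose $0<c_x<\frac{\eps\delta}{4}$ with $f_x>t+2c_x$ outside $B_x$. Finitely many of the sets $\{f_x-c_x<t\}$ cover $A$. Denote the corresponding functions $f_x-c_x$ by $f_i$, the neighborhoods by $B_i$, and put $f=\min_i f_i$. On $A$, we have $t-\frac{\eps\delta}{4}<f<t$, and $f_i=f$ can hold only in $B_i$.

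By Sard's theorem, we may perturb the constants $c_x$ so that almost every $s$ has the following property: at each point, the differentials of those $f_i$ which take the value $s$ there are linearly independent. Fix a compact set $J \subset [\delta,2\delta]$ of such values, of measure at least $(1-\eps)\delta$.

\textit{Step 2: Rounding the corners.} Put $F_\tau = -\tau \log \sum_i e^{-f_i/\tau}$ and $\lambda_i = e^{(F_\tau-f_i)/\tau}$. Then $\sum_i \lambda_i=1$, $F_\tau \leq f$, and $F_\tau \to f$ uniformly as $\tau \to 0$. Moreover,
\[dF_\tau = \sum_i \lambda_i \, df_i, \qquad D^2 F_\tau = \sum_i \lambda_i \, D^2 f_i - \frac{1}{2\tau} \sum_{i,j} \lambda_i \lambda_j \, (df_i-df_j)^{\otimes 2}.\]
We claim that, for small $\tau$ and all $s \in J$, the set $A \cap \{F_\tau=s\}$ is a regular level set with $H<k+\eps$.

Otherwise, there are $\tau \to 0$ and bad points converging to some $z \in A$ with $f(z) \in J$. We may assume that the weights $\lambda_i$ converge. Their limits vanish unless $f_i(z)=f(z)$. By linear independence, the limit of $dF_\tau$ is nonzero. If one limiting weight $\lambda_i$ equals $1$, the upper limit of $H$ is at most the mean curvature of the level set of $f_i$ at $z$, which is less than $k+\eps$. If two limiting weights $\lambda_i,\lambda_j$ are positive, then $df_i-df_j$ is not proportional to the limit of $dF_\tau$, again by linear independence. In that case $H \to -\infty$. Both alternatives are contradictory, and the claim follows.

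\textit{Step 3: Choice of the level.} For small $\tau$, we have $|dF_\tau| \leq 1+2\eps$ and $t-\eps\delta \leq F_\tau<t$ on $A$. The coarea formula and \eqref{tube} give
\[\int_J |A \cap \{F_\tau=s\}| \, ds \leq (1+2\eps) \vol \{\delta<t \leq (2+\eps)\delta\} \leq (1+C\eps) \, \delta \, |\Gamma|.\]
So there is an $s \in J$ with $|A \cap \{F_\tau=s\}| \leq (1+C\eps) \, |\Gamma|$. This level set is the boundary of
\[\Omega = \{t \leq \tfrac{\delta}{2}\} \cup (A \cap \{F_\tau \leq s\}).\]
Since $\vol(\Omega \setminus \Omega_0) \leq C\delta$, we conclude that $\mathcal{F}(\Omega) \leq \mathcal{F}(\Omega_0)+C\eps$. \hfill $\square$

\begin{thebibliography}{99}

\bibitem{BHHSZ} Y.~Bi, T.~Hao, S.~He, Y.~Shi, and J.~Zhu, \textit{A proof for the Riemannian positive mass theorem up to dimension 19,} arXiv:2603.02769

\bibitem{BZ} Y.~Bi and J.~Zhu, \textit{Riemannian Penrose inequality in all dimensions,} arXiv:2605.00680

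\bibitem{Bray} H.~Bray, \textit{Proof of the Riemannian Penrose inequality using the positive mass theorem,} J. Diff. Geom. 59, 177--267 (2001)

\bibitem{Bray2} H.~Bray, \textit{On the positive mass, Penrose, and ZAS inequalities in general dimension,} arXiv:1101.2230

\bibitem{BJ} H.~Bray and J.~Jauregui, \textit{A geometric theory of zero area singularities in general relativity,} arXiv:0909.0522

\bibitem{BL} H.~Bray and D.~Lee, \textit{On the Riemannian Penrose inequality in dimensions less than eight,} Duke Math. J. 148, 81--106 (2009)

\bibitem{BW} S.~Brendle and Y.~Wang, \textit{A dimension descent scheme for the positive mass theorem in arbitrary dimension,} arXiv:2604.08473

\bibitem{CZ} S.~Cecchini and R.~Zeidler, \textit{The positive mass theorem and distance estimates in the spin setting,} arXiv:2108.11972

\bibitem{Giusti} E.~Giusti, \textit{Minimal surfaces and functions of bounded variation,} Birkh\"auser, 1984

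\bibitem{GromovPS} M.~Gromov, \textit{Plateau-Stein manifolds,} Cent. Eur. J. Math. 12, 923--951 (2014)

\bibitem{Gromov4} M.~Gromov, \textit{Four lectures on scalar curvature,} arXiv:1908.10612

\bibitem{HI} G.~Huisken and T.~Ilmanen, \textit{The inverse mean curvature flow and the Riemannian Penrose inequality,} J. Diff. Geom. 59, 353--437 (2001)

\bibitem{Jauregui} J.~Jauregui, \textit{Invariants of the harmonic conformal class of an asymptotically flat manifold,} arXiv:1010.4268

\bibitem{KWW} M.~Khuri, J.~Wang, and J.~Wang, \textit{Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities,} arXiv:2606.23529

\bibitem{Kumar} S.~Kumar, \textit{Proof of the bounded conformal conjecture,} arXiv:2306.15322

\bibitem{LUY} M.~Lesourd, R.~Unger, and S.T.~Yau, \textit{The positive mass theorem with arbitrary ends,} arXiv:2103.02744

\bibitem{Liu} D.~Liu, \textit{Spectral Geroch conjecture and noncompact area enlargeable summands,} arXiv:2608.24853

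\bibitem{Maggi} F.~Maggi, \textit{Sets of finite perimeter and geometric variational problems,} Cambridge University Press, 2012

\bibitem{Meyers} N.~Meyers, \textit{An expansion about infinity for solutions of linear elliptic equations,} J. Math. Mech. 12, 247--264 (1963)

\bibitem{OpenAI} OpenAI, \textit{The spacetime Penrose inequality and enclosing area,} preprint, github.com/openai/math (2026)

\bibitem{Robbins} N.~Robbins, \textit{Zero area singularities in general relativity and inverse mean curvature flow,} arXiv:1008.1781

\bibitem{SY} R.~Schoen and S.T.~Yau, \textit{On the proof of the positive mass conjecture in general relativity,} Comm. Math. Phys. 65, 45--76 (1979)

\bibitem{Strang} G.~Strang, \textit{Maximal flow through a domain,} Math. Programming 26, 123--143 (1983)

\bibitem{WWX} J.~Wang, J.~Wang, and Z.~Xie, \textit{$L^\infty$-metrics on tori and Schoen's conjecture,} arXiv:2606.21325

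\bibitem{XWang} X.~Wang, \textit{The positive mass theorem under a spectral scalar curvature bound on spin manifolds,} arXiv:2607.27007

\bibitem{Witten} E.~Witten, \textit{A new proof of the positive energy theorem,} Comm. Math. Phys. 80, 381--402 (1981)

\bibitem{Zhu} J.~Zhu, \textit{Riemannian Penrose inequality without horizon in dimension three,} Trans. Amer. Math. Soc. 377 (2024)

\end{thebibliography}

\end{document}
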